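\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Hydrodynamic Limit and Kinetic Equations of Soliton Gases for the Kadomtsev--Petviashvili Equations in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We investigate gases of $N$ elastically interacting line solitons of
\[
(u_t+6uu_x+u_{xxx})_x+3\alpha^2u_{yy}=0,\qquad \alpha^2=\pm1,
\]
on space and time scales of order $N$. We assume that the spectral parameters are bounded and that their limiting distribution has finite logarithmic energy and does not charge zero amplitude. The following results hold at every density: (i). If the soliton distribution converges on one line at one time, then it converges in the whole plane at all times; (ii). The limit is a weak solution of the kinetic equations of two-dimensional soliton gases, and it agrees with classical solutions as long as they exist; (iii). For independent random parameters the limit is given by a fixed-point relation, and each soliton follows a characteristic surface. This justifies the kinetic theory proposed in [G. Biondini, T. Bonnemain, B. Doyon, G. El and G. Roberti, 2026]. The $y$-independent case is El's kinetic equation for the KdV equation, with condensates included.
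\end{abstract}

\section{Introduction}
This paper is concerned with the Kadomtsev--Petviashvili equations
\begin{equation}\label{KP}
(u_t+6uu_x+u_{xxx})_x+3\alpha^2u_{yy}=0,\qquad z=(x,y,t)\in\R^3,
\end{equation}
where $\alpha=i$ for KP-I and $\alpha=1$ for KP-II. The latter is a basic model for shallow water waves in two dimensions. A line soliton of \eqref{KP} is labelled by a pair $\xi=(p,q)$, whose entries we call its \emph{endpoints}. We fix $R>0$ and take $\xi$ in
\[
\Xi=\begin{cases}
\{(p,-\bar p):\ p\in\C,\ \operatorname{Re}p\ge0,\ |p|\le R\}&\text{for KP-I},\\
\{(p,q):\ -R\le q\le p\le R\}&\text{for KP-II}.
\end{cases}
\]
The wave vector $k(\xi)=(k_1,k_2,k_3)\in\R^3$ is defined by
\[
k(\xi)\cdot z=\vartheta(p,z)-\vartheta(q,z),\qquad
\vartheta(\kappa,z):=\kappa x+\alpha\kappa^2y-4\kappa^3t,
\]
so that $k_1=p-q\geq0$. The phase shift of two solitons is
\begin{equation}\label{K}
K(\xi,\xi'):=-\log|A(\xi,\xi')|,\qquad
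A(\xi,\xi'):=\frac{(p-p')(q-q')}{(p-q')(q-p')}.
\end{equation}

A soliton gas is a superposition of many solitons at a positive density. Let $f(\xi,z)\,d\mu(\xi)$ be the number of solitons of type $\xi$ per unit length in $x$, where $\mu$ is a reference measure. Kinetic theory postulates that the shifts \eqref{K} simply add up, however strongly the solitons overlap. This leads to the equations
\begin{equation}\label{kin1}
\partial_yf+\partial_x(s_2f)=0,\qquad \partial_tf+\partial_x(s_3f)=0,
\end{equation}
in which the effective slope $s_2$ and the effective velocity $s_3$ solve
\begin{equation}\label{kin2}
s_i(\xi)=-\frac{k_i(\xi)}{k_1(\xi)}+\frac1{k_1(\xi)}\int K(\xi,\xi')f(\xi')\big[s_i(\xi)-s_i(\xi')\big]\,d\mu(\xi').
\end{equation}
For the KdV equation, which is the case $\xi=(\eta,-\eta)$, this description is due to Zakharov \cite{Z} at low density and to El \cite{El} in general, see also \cite{EK}. Its two-dimensional version was proposed in \cite{BBDRE} for stationary KP-II gases, and by Biondini--Bonnemain--Doyon--El--Roberti \cite{BBDER} for time-dependent gases of elastically interacting line solitons. In \cite{BBDER} it was tested numerically against exact $N$-soliton solutions with random parameters.

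These derivations are formal. Rigorous limits of the same type are known for hard rods \cite{BDS} and for the box--ball system \cite{CS}, and Aggarwal--Nicoletti \cite{AN} recently treated the Toda lattice with independent random data of small density. For the KdV and modified KdV equations, Riemann--Hilbert methods give precise asymptotics of particular condensates \cite{GGJM,GGJMM}. Doyon \cite{D} constructed soliton positions in KdV gases under spectral and density conditions, and left the proof of the kinetic equation open. H\"ubner--Doyon \cite{HD} solved equations of this type by a contraction argument at the macroscopic level. All these results concern one space dimension. We are not aware of a derivation of \eqref{kin1}--\eqref{kin2} from \eqref{KP}.

Our aim is to give such a derivation. We start from the way in which Guo--Luo--Wei \cite{GLW} classified the solutions of $u_j''+2(\sum_lu_l^2)u_j=\eta_j^2u_j$ for an arbitrary number of components. They write $u_j=\sqrt{2\eta_j}\,[(I+M)^{-1}v]_j$, where $M'=vv^\top$ and all principal minors of $M$ are Cauchy determinants, and they prove the exact identity $\int u_j^2=2\eta_j$. (The matrix $M$ itself goes back to Kay--Moses \cite{KM}.) We use a local form of this identity: the fraction of the $j$-th mass lying to the left of a point is the probability that $j$ belongs to a random principal minor. Questions on the location of solitons then become questions on a discrete logarithmic gas, which can be handled uniformly in $N$.

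\subsection{Main results}
In the KP-II case, we say that $\xi$ and $\xi'$ \emph{interlace} if $q<q'<p<p'$ or $q'<q<p'<p$. A list $\xi_1,\cdots,\xi_N\in\Xi$ is called \emph{elastic} if its $2N$ endpoints are distinct and $A(\xi_j,\xi_l)>0$ for $j\ne l$. The sign condition is automatic for KP-I. For KP-II it says that no two entries interlace. Given an elastic list and numbers $c_j>0$, the $N$-soliton solution of \eqref{KP} is (cf. \cite{S})
\begin{equation}\label{tau}
u_N=2\partial_x^2\log\tau,\qquad \tau(z)=\sum_{S\subset\{1,\cdots,N\}}w_z(S),
\end{equation}
where
\[
w_z(S):=\prod_{j\in S}c_je^{k(\xi_j)\cdot z}\prod_{j,l\in S,\ j<l}A(\xi_j,\xi_l)>0 .
\]
Set
\begin{equation}\label{nu}
\pi_j(z):=\frac1{\tau(z)}\sum_{S\ni j}w_z(S),\qquad
\nu^N_z:=\frac1N\sum_{j=1}^N\pi_j(Nz)\,\delta_{\xi_j}.
\end{equation}
By Lemma~\ref{lem:mass} below, $u_N=2\sum_jk_1(\xi_j)\partial_x\pi_j$, and each $\partial_x\pi_j$ has integral one in $x$. For KdV, $\partial_x\pi_j$ is the square of the $j$-th normalized eigenfunction of $-\partial_x^2-u_N$. Thus $\nu_z^N$ counts the solitons to the left of $Nz$, and $\partial_x\nu^N_z$ is the microscopic version of $f\,d\mu$.

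We call a probability measure $\mu$ on $\Xi$ \emph{admissible} if $\mu\{p=q\}=0$, if its endpoint measure $m:=p_\#\mu+q_\#\mu$ satisfies
\begin{equation}\label{energy}
\iint\big|\log|\kappa-\kappa'|\big|\,dm(\kappa)\,dm(\kappa')<\infty,
\end{equation}
and, for KP-II, if no two points of its support interlace. Since interlacing is an open condition, the last requirement holds for every limit of empirical measures of elastic lists. Condition \eqref{energy} makes the four logarithms in \eqref{K} integrable. We write
\[
\mathcal N:=\{n\in L^\infty(\mu):0\le n\le1\},\qquad Kn(\xi):=\int K(\xi,\xi')n(\xi')\,d\mu(\xi').
\]
For a family $(n_z)_{z\in Z}$ in $\mathcal N$, where $Z\subset\R^3$, define the shifted phase
\begin{equation}\label{Y}
Y_z(\xi):=k(\xi)\cdot z-Kn_z(\xi).
\end{equation}
The family is called \emph{monotone} if
\begin{equation}\label{mono}
(n_z-n_{z'})(Y_z-Y_{z'})\ge0\quad\mu\text{-a.e.},\ \ \text{for all }z,z'\in Z.
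\end{equation}
We refer to $\{(x,0,0):x\in\R\}$ as the \emph{axis}. Our first result is the hydrodynamic limit.

\begin{theorem}\label{thm1}
For each $N$, let $u_N$ be given by \eqref{tau}, with an elastic list $\xi_j=\xi_j^N$ and arbitrary $c_j=c_j^N>0$. Suppose that $\mu_N:=\frac1N\sum_j\delta_{\xi_j}$ converges weakly to an admissible measure $\mu$, and that $\nu^N_{(x,0,0)}$ converges weakly for a dense set of $x\in\R$. Then
\[
\nu_z^N\rightharpoonup n_z\,\mu\quad\text{locally uniformly in }z\in\R^3,
\]
where $(n_z)_{z\in\R^3}$ is the only monotone family with the given limits on the axis. Moreover,
\[
u_N(Nz)\to\bar u(z):=2\partial_x\int k_1n_z\,d\mu\quad\text{in }\mathcal D'(\R^3),
\]
and $0\le\bar u\le C$ for a constant $C$ depending only on $R$.
\end{theorem}

By compactness, the convergence on the axis always holds along a subsequence. No randomness, smallness of the density or separation of the spectral parameters is required. The next theorem identifies \eqref{mono} as an integrated form of the kinetic equations.

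\begin{theorem}\label{thm2}
Let $\mu$ be admissible.

{\rm(i)} A monotone family on $\R^3$ has a jointly measurable version such that, for $\mu$-a.e. $\xi$, the function $z\mapsto Y_z(\xi)$ belongs to $C(\R^3)\cap H^1_{\rm loc}(\R^3)$ and
\begin{equation}\label{weak}
\operatorname{curl}_z\,(n\,\nabla_zY)=0\quad\text{in }\mathcal D'(\R^3).
\end{equation}

{\rm(ii)} Let $Z=\R\times(-T,T)^2$, and let $z\mapsto n_z$ be a $C^1$ map from $Z$ to the bounded Borel functions on $\Xi$, with $0\le n_z\le1$. Assume that, for $\mu$-a.e. $\xi$,
\begin{equation}\label{class}
\nabla_zn=f\cdot(1,-s_2,-s_3)\quad\text{in }Z,
\end{equation}
where $s_2,s_3$ are bounded and continuous in $z$ and satisfy \eqref{kin2}, and that $f\ge0$ and $Kf\le k_1$ on the axis. Then $(n_z)_{z\in Z}$ is monotone. If it agrees on the axis with the limit in Theorem~\ref{thm1}, then it does so on all of $Z$.
\end{theorem}

Note that \eqref{kin1} is obtained from \eqref{class} by cross-differentiation. For $C^1$ families, \eqref{weak} reads
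\begin{equation}\label{cross}
\nabla_zn\times(k-K\nabla_zn)=0,
\end{equation}
and under \eqref{class} this is exactly \eqref{kin2} wherever $f\ne0$. Hence \eqref{weak} is the weak form of \eqref{kin1}--\eqref{kin2}. It still makes sense when a soliton is parallel to the $x$-axis. The case $Kf=k_1$ is the soliton condensate, and it is allowed throughout.

We finally turn to random gases, and show that they realize all data for which no soliton is lost at infinity.

\begin{theorem}\label{thm3}
Let $\mu$ be admissible, and let $(\xi_j,\sigma_j)_{j\ge1}$ be independent with the law $\Pi=d\mu(\xi)\,dF_\xi(\sigma)$, where each $F_\xi$ is a probability distribution function on $\R$. Take $c_j^N=e^{-N\sigma_j}$. Then the following hold almost surely.

{\rm(i)} Theorem~\ref{thm1} applies, and for every $z$ the limit $n_z$ is the unique solution $n\in\mathcal N$ of
\begin{equation}\label{FP}
F_\xi\big(Y(\xi)-\big)\le n(\xi)\le F_\xi\big(Y(\xi)\big)\ \ \mu\text{-a.e.},\qquad Y=k\cdot z-Kn.
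\end{equation}

{\rm(ii)} For all $j$ and $z$, we have $\pi_j(Nz)\to1$ if $Y_z(\xi_j)>\sigma_j$, and $\pi_j(Nz)\to0$ if $Y_z(\xi_j)<\sigma_j$.

Furthermore, consider any monotone family on the axis for which $\int n_{(x,0,0)}d\mu$ tends to $0$ as $x\to-\infty$ and to $1$ as $x\to+\infty$. It is the restriction of such a limit, and so has a unique monotone extension to $\R^3$.
\end{theorem}

\begin{remark}
Our results concern exact solutions of the form \eqref{tau}, and we obtain no rate of convergence. We do not treat radiation, or the resonant KP-II solitons described in \cite{KW}, which lie outside the elastic kinetic theory.
\end{remark}

Let us outline the proof of Theorem~\ref{thm1}. As in Lax--Levermore \cite{LL}, only the terms of \eqref{tau} within a factor $e^{o(N^2)}$ of the largest one matter. In our generality one cannot pass to the limit in the corresponding maximization problem, because the $c_j$ are arbitrary and nearby endpoints may contribute far more than $N^2$ to $\log w_z(S)$. Instead, we take dominant sets at two points and exchange some of their elements. The constants $c_j$ then cancel exactly. The main task is to choose the exchanged set so that the singular part of the interaction is either small or of a favourable sign. For KP-II we achieve this by exchanging entire levels of a height function, a device related to the cluster swapping of \cite{Sh}. This gives \eqref{mono}, and uniqueness follows from the positivity of the logarithmic energy.

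The use of this positivity for soliton gases appears in \cite{KT,D}. The phase \eqref{Y} and relations of the form \eqref{FP} are known in generalized hydrodynamics from \cite{DSY,HD}.

The paper proceeds as follows. Section~2 contains the local mass identity and the properties of the energy. In Section~3 we prove \eqref{mono} for limits of dominant sets. Theorems~\ref{thm1} and \ref{thm2} are proved in Section~4, and Theorem~\ref{thm3} in Section~5.

\section{Determinant Solutions and Logarithmic Energy}
This section collects two preliminary facts. Subsection 2.1 relates $\pi_j$ to the wave field, and Subsection 2.2 shows that $K$ is positive definite. From now on, $\mu$ is admissible. By \eqref{energy}, neither $m$ nor $\mu$ has atoms, and $K\in L^1(\mu\otimes\mu)$.

\subsection{A local mass identity}
For an elastic list $\xi_j=(p_j,q_j)$, set
\[
v_j:=\sqrt{c_j(p_j-q_j)}\,e^{\vartheta(p_j,z)},\quad
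\tilde v_j:=\sqrt{c_j(p_j-q_j)}\,e^{-\vartheta(q_j,z)},\quad
M_{jl}:=\frac{v_j\tilde v_l}{p_j-q_l}.
\]

\begin{lemma}\label{lem:mass}
We have $\tau=\det(I+M)$. The vectors $\phi:=(I+M)^{-1}v$ and $\tilde\phi:=(I+M^\top)^{-1}\tilde v$ satisfy
\[
\pi_j=\int_{-\infty}^x\phi_j\tilde\phi_j\,dx',\qquad
\int_\R\phi_j\tilde\phi_j\,dx=1,\qquad
u_N=2\sum_{j=1}^Nk_1(\xi_j)\,\partial_x\pi_j .
\]
\end{lemma}

\begin{proof}
By Cauchy's determinant formula, the principal minor of $M$ indexed by $S$ equals $w_z(S)$. Summing over $S$ gives $\tau=\det(I+M)$. The same expansion and Cramer's rule give
\[
[(I+M)^{-1}]_{jj}=\frac1\tau\sum_{S\not\ni j}w_z(S)=1-\pi_j .
\]
Since $\partial_xM=v\tilde v^\top$, we have $\partial_x(I+M)^{-1}=-\phi\tilde\phi^\top$, and so $\partial_x\pi_j=\phi_j\tilde\phi_j$. As all $k_1(\xi_j)$ are positive, the empty set dominates \eqref{tau} when $x\to-\infty$, and the full set does when $x\to+\infty$. Hence $\pi_j$ has the limits $0$ and $1$. The last identity follows from $\partial_x\log\tau=\sum_jk_1(\xi_j)\pi_j$.
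\end{proof}

When $\xi_j=(\eta_j,-\eta_j)$, we have $\tilde\phi=\phi$, and the functions $\sqrt{2\eta_j}\,\phi_j$ are the solutions classified in \cite{GLW}.

\subsection{Positivity of the interaction}
We first check that almost every soliton is determined by one of its endpoints.

\begin{lemma}\label{lem:Gamma}
There is a Borel set $\Gamma\subset\operatorname{supp}\mu\setminus\{p=q\}$ with $\mu(\Gamma)=1$ such that distinct elements of $\Gamma$ have no common endpoint, and
\begin{equation}\label{pot}
\int\Big(\big|\log|p-\kappa|\big|+\big|\log|q-\kappa|\big|\Big)\,dm(\kappa)<\infty\quad\text{for all }(p,q)\in\Gamma.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{energy}, \eqref{pot} holds $\mu$-a.e. For KP-I there is nothing more to prove. For KP-II, since $m$ has no atoms, it is enough to show that only countably many $\kappa$ are endpoints of two elements of $\operatorname{supp}\mu\setminus\{p=q\}$.

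Given such a $\kappa$, name the two other endpoints $a,b$ so that $\kappa,a,b$ are in positive cyclic order on $\R\cup\{\infty\}$. Choose an ordered triple of disjoint intervals with rational ends which contain $\kappa,a,b$, respectively. Suppose that $\kappa'>\kappa$, with partners $a',b'$, receives the same triple. Then $\kappa,\kappa',a,b'$ are in positive cyclic order. Hence the solitons with endpoints $\{\kappa,a\}$ and $\{\kappa',b'\}$ interlace, which is impossible. The triple therefore determines $\kappa$.
\end{proof}

For signed measures on $\C$ and for $g\in L^\infty(\mu)$, define
\[
\E(\omega,\omega'):=-\iint\log|\kappa-\kappa'|\,d\omega(\kappa)\,d\omega'(\kappa'),\qquad
\omega[g]:=p_\#(g\mu)-q_\#(g\mu).
\]
Then
\begin{equation}\label{dict}
\E(\omega[g],\omega[g'])=\int g\,Kg'\,d\mu,\qquad
\int\vartheta(\cdot,z)\,d\omega[g]=\int(k\cdot z)\,g\,d\mu .
\end{equation}
For $\delta>0$ we separate off the short-range kernel
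\begin{equation}\label{short}
r_\delta(s):=\int_0^\delta\frac{(\ell-s)_+}{\ell^2}\,d\ell
=\Big(\log\frac\delta s-1+\frac s\delta\Big)\one_{\{s\le\delta\}}.
\end{equation}
It satisfies $0\le r_\delta(s)\le\log_+(\delta/s)$, and in particular $sr_\delta(s)\le\delta$. The function $-\log s-r_\delta(s)$ extends continuously to $s=0$. Let $\E_\delta$ be the bilinear form with this continuous kernel. By \eqref{energy},
\[
e_\delta:=\iint r_\delta(|\kappa-\kappa'|)\,dm\,dm\to0\quad\text{as }\delta\to0.
\]

\begin{lemma}\label{lem:energy}
Let $\mathcal M$ be the set of signed measures with $|\omega|\le m$. Then $|\E-\E_\delta|\le e_\delta$ on $\mathcal M\times\mathcal M$, and $\E$ is weakly continuous there. Moreover, $\|g\|_K:=(\int gKg\,d\mu)^{1/2}$ is a norm on $L^\infty(\mu)$, it induces the weak-$*$ topology on $\mathcal N$, and
\begin{equation}\label{dual}
\Big|\int(k\cdot z)\,g\,d\mu\Big|\le C_R|z|\,\|g\|_K.
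\end{equation}
\end{lemma}

\begin{proof}
The first bound is immediate. It exhibits $\E$ as a uniform limit of weakly continuous forms.

We use the following classical fact \cite[Chapter I]{L}. If $\omega$ is a compactly supported signed measure on $\C$ with total mass zero and $|\omega|$ has finite energy, then $U=-\log|\cdot|*\omega$ satisfies $\int|\nabla U|^2=2\pi\E(\omega,\omega)$. Since $-\Delta U=2\pi\omega$, it follows that
\[
\Big|\int\varphi\,d\omega\Big|^2\le\frac1{2\pi}\|\nabla\varphi\|_{L^2}^2\,\E(\omega,\omega),\qquad\varphi\in C_c^\infty(\C).
\]
Taking $\omega=\omega[g]$ and a cut-off of $\vartheta(\cdot,z)$ for $\varphi$ yields \eqref{dual}.

If $\|g\|_K=0$, then $\omega[g]=0$. By Lemma~\ref{lem:Gamma}, $\int_Gg\,d\mu=\omega[g](p(G))=0$ for all compact $G\subset\Gamma$, and so $g=0$. Finally, the identity map from the weak-$*$ compact set $\mathcal N$ to $(\mathcal N,\|\cdot\|_K)$ is continuous by the first assertion. It is thus a homeomorphism.
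\end{proof}

\section{Monotonicity of Dominant Terms}
In this section we establish the main inequality of the paper. We consider elastic lists with $\mu_N\rightharpoonup\mu$, where $N$ may run through a subsequence. For $S\subset\{1,\cdots,N\}$, write $\nu[S]:=\frac1N\sum_{j\in S}\delta_{\xi_j}$. Since $0\le\nu[S]\le\mu_N$, every weak limit of such measures has the form $n\mu$ with $n\in\mathcal N$. A sequence of sets $S_N$ is called \emph{dominant at $z$} if
\[
\log w_{Nz}(S_N)\ge\log\tau(Nz)-o(N^2).
\]

\begin{proposition}\label{prop}
Let $S_N$ and $S_N'$ be dominant at $z$ and $z'$, and suppose that $\nu[S_N]\rightharpoonup n\mu$ and $\nu[S_N']\rightharpoonup n'\mu$. Then $g:=n-n'$ satisfies
\[
g\,\big(k\cdot(z-z')-Kg\big)\ge0\quad\mu\text{-a.e.}
\]
In particular, $n=n'$ if $z=z'$.
\end{proposition}

We choose the sets to be exchanged in Subsection 3.1, and carry out the exchange in Subsection 3.2. Let $d:=\one_{S_N}-\one_{S_N'}$, let $D$ be the symmetric difference of $S_N$ and $S_N'$, and put
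\[
\omega_B:=\frac1N\sum_{j\in B}d_j(\delta_{p_j}-\delta_{q_j}),\qquad B\subset D.
\]
Then $\omega_D\rightharpoonup\omega[g]$. Also $|\omega_B|\le p_\#\mu_N+q_\#\mu_N$, so all weak limits of the $\omega_B$ lie in $\mathcal M$.

\subsection{A cutting lemma}
For KP-I, we call $G\subset\Gamma$ \emph{simple} if it is compact. For KP-II, we call it simple if there is a finite union of intervals $E\subset\R$ with
\begin{equation}\label{simple}
G=\{\xi\in\Gamma:p\in E\}=\{\xi\in\Gamma:q\in E\}.
\end{equation}

\begin{lemma}\label{lem:dense}
Every Borel subset of $\Gamma$ can be approximated in $\mu$-measure by simple sets.
\end{lemma}

\begin{proof}
For KP-I this is inner regularity. For KP-II the simple sets form an algebra. It therefore suffices to show that each set $H=\{\xi\in\Gamma:a<q<p<b\}$ is, up to a null set, a countable union of simple sets, since the sets $H$ generate the Borel $\sigma$-algebra.

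Let $O$ be the union of the open intervals $(q,p)$ over $\xi\in H$. Countably many of them, say $(q^{(i)},p^{(i)})$, cover $O$. Elements of $\Gamma$ neither interlace nor share endpoints, so $E=[q^{(i)},p^{(i)}]$ defines a simple set $G_i\subset H$. If $\xi\in H$ lies in no $G_i$, then $p\notin O$ and $(q,p)\subset O$. Thus $p$ is the right end of a component of $O$. There are only countably many such points, and so these $\xi$ form a null set.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $G$ be simple and $\varepsilon>0$. There exist $\delta\in(0,\varepsilon)$ and sets $B=B_N\subset D$ such that
\begin{equation}\label{cut1}
\iint r_\delta(|\kappa-\kappa'|)\,d\omega_B(\kappa)\,d\omega_{D\setminus B}(\kappa')\ge-\varepsilon,
\end{equation}
and every weak limit point $\omega$ of $\omega_B$ satisfies
\begin{equation}\label{cut2}
\Big|\int\varphi\,d\big(\omega-\omega[g\one_G]\big)\Big|\le\varepsilon\|\varphi\|_{C^1}\quad\text{for all }\varphi\in C_c^1(\C).
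\end{equation}
\end{lemma}

\begin{proof}
We may assume that $G\ne\emptyset$. The two equations need different arguments.

\medskip\noindent\textbf{Case 1. KP-I.}
Let $\varrho(\kappa)$ be the distance from $\kappa$ to $p(G)\cup q(G)$. By symmetry, $\varrho(p)=\varrho(q)$ on $\Xi$. The compact sets $G_\rho:=\{\xi\in\Xi:\varrho(p)\le\rho\}$ decrease to $G$ as $\rho\downarrow0$. Fix $\rho_0>0$ with $\mu(G_{2\rho_0}\setminus G)\le\varepsilon/4$, and set
\[
B(\rho):=\{j\in D:\xi_j\in G_\rho\},\qquad\rho_0\le\rho\le2\rho_0 .
\]
If $\kappa$ is an endpoint from $B(\rho)$ and $\kappa'$ is one from $D\setminus B(\rho)$, then $\varrho(\kappa)\le\rho<\varrho(\kappa')$. For a given pair of endpoints, this confines $\rho$ to a set of length at most $|\kappa-\kappa'|$. There are at most $4N^2$ pairs, and $sr_\delta(s)\le\delta$. Hence
\[
\frac1{\rho_0}\int_{\rho_0}^{2\rho_0}\iint r_\delta\,d|\omega_{B(\rho)}|\,d|\omega_{D\setminus B(\rho)}|\;d\rho\le\frac{4\delta}{\rho_0}.
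\]
If $\delta<\min\{\varepsilon,\varepsilon\rho_0/4\}$, then \eqref{cut1} holds for $B=B(\rho_N)$ with a suitable $\rho_N$.

The continuous function $\chi(\xi):=(1-\varrho(p)/\rho_0)_+$ satisfies $\one_G\le\chi\le\one_{G_{\rho_N}}\le\one_{G_{2\rho_0}}$. In total variation, $\omega_B$ differs from $\frac1N\sum_j\chi(\xi_j)d_j(\delta_{p_j}-\delta_{q_j})$ by at most $2\int(\one_{G_{2\rho_0}}-\chi)\,d\mu_N$, whose upper limit is at most $\varepsilon/2$. The latter measure converges weakly to $\omega[g\chi]$, which differs from $\omega[g\one_G]$ by at most $\varepsilon/2$. This proves \eqref{cut2}.

\medskip\noindent\textbf{Case 2. KP-II.}
Consider the integer-valued height function
\[
h(s):=N\omega_D((-\infty,s]),
\]
which jumps by $\pm1$ at each endpoint $\kappa$ from $D$. We call the half-integer $\frac12(h(\kappa-)+h(\kappa))$ the \emph{level} of $\kappa$. Levels have the following two properties.

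(a) The two endpoints of any $j\in D$ have the same level. Indeed, $(q_j,p_j)$ contains both or neither of the endpoints of every other soliton. Hence $h(p_j-)=h(q_j)$, while the jumps at $p_j$ and $q_j$ are opposite.

(b) For an interval $Q$ and a half-integer $\lambda$, the jumps in $Q$ of level $\lambda$ add up to either $0$ or $\operatorname{sgn}\omega_D(Q)$. Indeed, their sum is the increment of $\one_{\{h>\lambda\}}$ across $Q$.

Let $E$ be as in \eqref{simple}, and let $b$ be the number of its components. Let $T_\delta$ be the set of $\xi\in\Xi$ which have exactly one endpoint in $E$, or have an endpoint at distance at most $\delta$ from the finite set $\partial E$. The set $T_\delta$ is closed. By \eqref{simple} and $m(\partial E)=0$, we have $\mu(T_\delta)\to0$ as $\delta\to0$. Fix $\delta<\varepsilon$ with $(1+2R)\,b\,\mu(T_\delta)\le\varepsilon$.

Let $\Lambda$ be the set of levels of those $j\in D$ with $\xi_j\in T_\delta$, so that $\limsup\#\Lambda/N\le\mu(T_\delta)$. Define
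\[
B:=\{j\in D:\ p_j,q_j\in E\ \text{ and the level of $j$ is not in }\Lambda\}.
\]
Let $\omega^\Lambda$ be the part of $\omega_D$ carried by the endpoints with level in $\Lambda$. By (a), an endpoint in $E$ whose level is not in $\Lambda$ belongs to a soliton outside $T_\delta$, and hence to one in $B$. Therefore
\begin{equation}\label{B}
\omega_B=\one_E\,(\omega_D-\omega^\Lambda).
\end{equation}

We claim that $\omega_B(Q)\,\omega_{D\setminus B}(Q)\ge0$ for every interval $Q$ of length at most $\delta$. If $Q\not\subset E$, then each point of $Q\cap E$ is within $\delta$ of $\partial E$, and so $\omega_B(Q)=0$. If $Q\subset E$, then by \eqref{B} the two factors collect the jumps in $Q$ with levels outside $\Lambda$ and inside $\Lambda$, respectively. By (b), each factor is zero or has the sign of $\omega_D(Q)$. This proves the claim. The two measures have disjoint finite supports, so \eqref{short} gives
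\[
\iint r_\delta\,d\omega_B\,d\omega_{D\setminus B}
=\int_0^\delta\int_\R\omega_B((a,a+\ell])\,\omega_{D\setminus B}((a,a+\ell])\,da\,\frac{d\ell}{\ell^2}\ge0 .
\]
This implies \eqref{cut1}.

Since $m(\partial E)=0$, we have $\one_E\omega_D\rightharpoonup\one_E\omega[g]=\omega[g\one_G]$. By (b), $|\omega^\Lambda(Q)|\le\#\Lambda/N$ for every interval $Q$. The distribution function of $\one_E\omega^\Lambda$ is thus bounded by $b\,\#\Lambda/N$. Integrating by parts on $[-R,R]$, we get
\[
\Big|\int_E\varphi\,d\omega^\Lambda\Big|\le(1+2R)\,b\,\frac{\#\Lambda}N\,\|\varphi\|_{C^1}.
\]
Now \eqref{cut2} follows from \eqref{B} and the choice of $\delta$.
\end{proof}

\subsection{The exchange inequality}
We now compare the pair $(S_N,S_N')$ with the pair obtained by exchanging the elements of $B$.

\begin{proof}[\normalfont\bfseries Proof of Proposition~\ref{prop}]
For $B\subset D$, define $\tilde S$ and $\tilde S'$ by
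\[
\one_{\tilde S}=\one_{S_N}-d\one_B,\qquad\one_{\tilde S'}=\one_{S_N'}+d\one_B.
\]
The logarithm of $w_z(S)$ is a quadratic polynomial in $\one_S$. Expanding it, we find that the $c_j$ drop out and
\begin{align*}
\log\frac{w_{Nz}(S_N)\,w_{Nz'}(S_N')}{w_{Nz}(\tilde S)\,w_{Nz'}(\tilde S')}
&=N\sum_{j\in B}d_j\,k(\xi_j)\cdot(z-z')-\sum_{j\in B}\sum_{l\in D\setminus B}d_jd_lK(\xi_j,\xi_l)\\
&=N^2\Big(\int\vartheta(\cdot,z-z')\,d\omega_B-\E(\omega_B,\omega_{D\setminus B})\Big).
\end{align*}
Every weight is at most $\tau$. By dominance, the left-hand side is therefore at least $-o(N^2)$, uniformly in $B$.

Let $G$ be simple, take $\delta$ and $B$ from Lemma~\ref{lem:cut}, and pass to a subsequence with $\omega_B\rightharpoonup\omega$. By \eqref{cut1} and the continuity of the kernel of $\E_\delta$,
\[
\int\vartheta(\cdot,z-z')\,d\omega\ge\E_\delta(\omega,\omega[g]-\omega)-\varepsilon
\ge\E(\omega,\omega[g]-\omega)-e_\delta-\varepsilon .
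\]
Here we used that $\omega$ and $\omega[g]-\omega$ belong to $\mathcal M$. As $\varepsilon\to0$, \eqref{cut2} gives $\omega\rightharpoonup\omega[g\one_G]$. Lemma~\ref{lem:energy} and \eqref{dict} then yield
\begin{equation}\label{cutineq}
\int_Gk\cdot(z-z')\,g\,d\mu\ge\int_G\int_{\Gamma\setminus G}K(\xi,\xi')g(\xi)g(\xi')\,d\mu(\xi')\,d\mu(\xi).
\end{equation}
Since $K\in L^1(\mu\otimes\mu)$, Lemma~\ref{lem:dense} extends \eqref{cutineq} to all Borel sets $G\subset\Gamma$.

Split a Borel set $G$ into finitely many pieces of diameter at most $\ell$, and add up \eqref{cutineq} over the pieces. As $|g|\le1$, we obtain
\[
\int_Gg\,\big(k\cdot(z-z')-Kg\big)\,d\mu\ge-\iint_{|\xi-\xi'|\le\ell}|K|\,d\mu\,d\mu .
\]
The right-hand side tends to zero with $\ell$, because $\mu$ has no atoms. Since $G$ is arbitrary, the stated inequality follows. When $z=z'$, its integral gives $\|g\|_K^2\le0$, and so $g=0$.
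\end{proof}

\section{Hydrodynamic Limit and Kinetic Equations}
This section proves Theorems~\ref{thm1} and \ref{thm2}. We first show that a monotone family is determined by its values on the axis, and then combine this with Proposition~\ref{prop}.

\subsection{Uniqueness of monotone families}

\begin{lemma}\label{lem:unique}
{\rm(i)} Given $z$ and nondecreasing functions $F_\xi$, the relation \eqref{FP} has at most one solution in $\mathcal N$.

{\rm(ii)} Let $(n_z)_{z\in Z}$ be monotone, where $Z$ contains the axis. Then
\begin{equation}\label{Lip}
\|n_z-n_{z'}\|_K\le C_R|z-z'|,
\end{equation}
and $z\mapsto Y_z(\xi)$ is continuous for every $\xi\in\Gamma$. There are nondecreasing right-continuous functions $F_\xi:\R\to[0,1]$, measurable in $\xi$ and depending only on the values of the family on the axis, such that every $n_z$ solves \eqref{FP}. In particular, those values determine the family.
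\end{lemma}

\begin{proof}
(i) Two solutions satisfy $(n-\tilde n)(Y-\tilde Y)\ge0$, and $Y-\tilde Y=-K(n-\tilde n)$. Integration gives $\|n-\tilde n\|_K=0$.

(ii) Integrating \eqref{mono} gives
\begin{equation}\label{coerc}
\|n_z-n_{z'}\|_K^2\le\int k\cdot(z-z')\,(n_z-n_{z'})\,d\mu,
\end{equation}
and \eqref{Lip} follows from \eqref{dual}. By Lemma~\ref{lem:energy}, $z\mapsto n_z$ is weak-$*$ continuous. For $\xi\in\Gamma$ we have $K(\xi,\cdot)\in L^1(\mu)$ by \eqref{pot}. Hence $Y_z(\xi)-k(\xi)\cdot z$ is continuous and bounded in $z$.

Let $X$ be the set of rational points of the axis. Since $k_1(\xi)>0$, the set $\{Y_\zeta(\xi):\zeta\in X\}$ is dense in $\R$. Fix Borel representatives of $n_\zeta$ for $\zeta\in X$, and define
\[
F_\xi(\sigma):=\inf\{n_\zeta(\xi):\ \zeta\in X,\ Y_\zeta(\xi)>\sigma\}.
\]
This is nondecreasing and right-continuous in $\sigma$, and measurable in $\xi$. Fix $z\in Z$. For a.e. $\xi$, \eqref{mono} holds for $z$ and all $\zeta\in X$ at once, which gives $n_z(\xi)\le F_\xi(Y_z(\xi))$. If $\sigma<Y_z(\xi)$, choose $\zeta\in X$ with $\sigma<Y_\zeta(\xi)<Y_z(\xi)$. Then $F_\xi(\sigma)\le n_\zeta(\xi)\le n_z(\xi)$. This proves \eqref{FP}.
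\end{proof}

\subsection{Convergence}
Let $\|\cdot\|_*$ be the bounded Lipschitz norm, which metrizes weak convergence on the compact set of sub-probability measures on $\Xi$. We call $S$ \emph{heavy at $z$} if $w_{Nz}(S)\ge4^{-N}\tau(Nz)$. Any maximizer $S_z^N$ of $w_{Nz}$ is heavy. The sets which are not heavy have total weight at most $2^{-N}\tau(Nz)$.

\begin{proof}[\normalfont\bfseries Proof of Theorem~\ref{thm1}]
\textbf{Step 1. Concentration.} This step uses only $\mu_N\rightharpoonup\mu$. Let $W\subset\R^3$ be bounded and $\varepsilon>0$. We claim that there are $\rho>0$ and $N_0$ such that
\begin{equation}\label{conc}
\|\nu[S]-\nu[S']\|_*\le\varepsilon
\end{equation}
whenever $N\ge N_0$ and $S,S'$ are heavy at points $z,z'\in W$ with $|z-z'|\le\rho$.

Otherwise, along a subsequence, there are sets $S_N,S_N'$ which are heavy at points converging to the same $z$, and for which $\nu[S_N]$ and $\nu[S_N']$ have different limits. The functions $N^{-2}\log w_{Nz}(S)$ and $N^{-2}\log\tau(Nz)$ are Lipschitz in $z$, uniformly in $N$ and $S$. Both sequences are therefore dominant at $z$. This contradicts Proposition~\ref{prop}.

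By \eqref{nu}, $\nu_z^N$ is the average of $\nu[S]$ with the weights $w_{Nz}(S)/\tau(Nz)$. Hence \eqref{conc} implies
\begin{equation}\label{conc2}
\sup_{z\in W}\ \max_{S\text{ heavy at }z}\|\nu_z^N-\nu[S]\|_*\to0 .
\end{equation}

\noindent\textbf{Step 2. Identification of the limit.} By \eqref{conc} and \eqref{conc2}, the maps $z\mapsto\nu_z^N$ are asymptotically equicontinuous on bounded sets. By the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence which converges locally uniformly to a continuous map $z\mapsto n_z\mu$. By \eqref{conc2}, $\nu[S_z^N]$ has the same limit, so Proposition~\ref{prop} shows that $(n_z)$ is monotone. Its values on the axis are fixed by the hypothesis and by continuity. Lemma~\ref{lem:unique} shows that the limit is independent of the subsequence.

\medskip\noindent\textbf{Step 3. The wave field.} Lemma~\ref{lem:mass} gives $u_N(Nz)=2\partial_x\int k_1\,d\nu_z^N$, and the convergence in $\mathcal D'(\R^3)$ follows. By \eqref{coerc}, the function $\int k_1n_z\,d\mu$ is nondecreasing in $x$. By \eqref{dual} and \eqref{Lip}, it is Lipschitz with constant $C_R^2$. Thus $0\le\bar u\le2C_R^2$.
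\end{proof}

\subsection{The kinetic equations}
It remains to pass between \eqref{mono} and the differential equations.

\begin{proof}[\normalfont\bfseries Proof of Theorem~\ref{thm2}]
(i) The map $z\mapsto n_z$ is weakly continuous into the separable space $L^2(\mu)$, and so it has a jointly measurable version. The continuity of $Y$ was shown in Lemma~\ref{lem:unique}.

The sets $\Gamma_L:=\{\xi\in\Gamma:\int|K(\xi,\cdot)|\,d\mu\le L\}$ exhaust $\Gamma$. If $g$ is bounded and vanishes outside $\Gamma_L$, then the symmetry of $K$ gives $\|g\|_K^2\le L\|g\|_{L^2(\mu)}^2$. By the Cauchy--Schwarz inequality for $\|\cdot\|_K$ and \eqref{Lip},
\[
\Big|\int g\,K(n_z-n_{z'})\,d\mu\Big|\le C_R\sqrt L\,|z-z'|\,\|g\|_{L^2(\mu)}.
\]
Hence $z\mapsto Y_z$ is Lipschitz into $L^2(\Gamma_L,\mu)$. Its difference quotients are bounded in $L^2(\Gamma_L\times W)$ for every ball $W$. By Fatou's lemma, for a.e. $\xi$ a sequence of difference quotients is bounded in $L^2(W)$. Thus $Y_\cdot(\xi)\in H^1_{\rm loc}(\R^3)$ for a.e. $\xi$.

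Let $F_\xi$ be given by Lemma~\ref{lem:unique}, and put $\Phi_\xi(\sigma):=\int_0^\sigma F_\xi$. By Fubini's theorem, for a.e. $\xi$ the inequalities \eqref{FP} hold at a.e. $z$. The function $\Phi_\xi$ is Lipschitz, and its derivative equals $F_\xi$ outside the countable set of jumps of $F_\xi$. On the preimage of that set, $\nabla_zY$ vanishes a.e. The chain rule therefore gives
\[
n\,\nabla_zY=\nabla_z\big(\Phi_\xi(Y)\big),
\]
which proves \eqref{weak}.

(ii) Fix $\xi\in\Gamma$ for which the assumptions hold. By \eqref{class},
\[
\nabla_zY=\big(k_1-Kf,\ k_2+K(s_2f),\ k_3+K(s_3f)\big).
\]
So \eqref{kin2} says that $Y$ is annihilated by $\partial_y+s_2\partial_x$ and $\partial_t+s_3\partial_x$. The same holds for $n$ by \eqref{class}. Since $s_2,s_3$ are bounded and continuous, Peano's theorem provides integral curves across $Z$. Starting at any $z\in Z$, follow one of the second field to $t=0$, and then one of the first field to $y=0$. This shows that $(n_z(\xi),Y_z(\xi))=(n_\zeta(\xi),Y_\zeta(\xi))$ for some $\zeta$ on the axis. There both functions are nondecreasing in $x$, because $f\ge0$ and $Kf\le k_1$. This gives \eqref{mono}. The last assertion follows from Lemma~\ref{lem:unique}.
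\end{proof}

\begin{remark}
Suppose that $\mu(\Gamma_L)=1$ for some $L$, and that the $F_\xi$ are uniformly Lipschitz. Then $K$ is bounded on $L^2(\mu)$, and $n=F_\xi(Y)$ is Lipschitz from $\R^3$ into $L^2(\mu)$. The chain rule then shows that \eqref{cross} holds almost everywhere.
\end{remark}

\section{Random Gases and Soliton Trajectories}
In this section we prove Theorem~\ref{thm3}. For independent parameters, the short-range interaction is controlled by the law of large numbers, so the functions $F_\xi$ can be read off from the constants $c_j$. Let
\[
K_\delta(\xi,\xi'):=\E_\delta(\delta_p-\delta_q,\delta_{p'}-\delta_{q'}),\qquad
\bar r_\delta(\xi,\xi'):=\sum_{\kappa\in\{p,q\}}\ \sum_{\kappa'\in\{p',q'\}}r_\delta(|\kappa-\kappa'|).
\]
Then $K_\delta$ is continuous on $\Xi\times\Xi$, $|K-K_\delta|\le\bar r_\delta$, and $\iint\bar r_\delta\,d\mu\,d\mu=e_\delta$.

\begin{proof}[\normalfont\bfseries Proof of Theorem~\ref{thm3}]
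Almost surely, all $\xi_j$ lie in $\Gamma$, the lists are elastic, and $\frac1N\sum_j\delta_{(\xi_j,\sigma_j)}\rightharpoonup\Pi$. Hoeffding's strong law \cite{H} states that the average of an integrable symmetric kernel over distinct pairs from an i.i.d. sample converges almost surely to its mean. Together with the ordinary strong law, it gives almost surely, for all rational $\delta>0$ and all $j$,
\begin{equation}\label{LLN}
\frac1{N^2}\sum_{l\ne l'}\bar r_\delta(\xi_l,\xi_{l'})\to e_\delta,\qquad
\frac1N\sum_{l:\,l\ne j}\bar r_\delta(\xi_j,\xi_l)\to\int\bar r_\delta(\xi_j,\cdot)\,d\mu .
\end{equation}
Fix a realization with these properties and a point $z$. Setting
\[
Y_j(S):=k(\xi_j)\cdot z-\frac1N\sum_{l\in S\setminus\{j\}}K(\xi_j,\xi_l),
\]
we have
\begin{equation}\label{flip}
\frac{w_{Nz}(S\cup\{j\})}{w_{Nz}(S\setminus\{j\})}=e^{N(Y_j(S)-\sigma_j)}.
\end{equation}

(i) Let $S=S_z^N$ be a maximizer. Every subsequence has a further subsequence along which $\frac1N\sum_{j\in S}\delta_{(\xi_j,\sigma_j)}\rightharpoonup\chi\Pi$, with $0\le\chi\le1$. Then $\nu[S]\rightharpoonup n\mu$, where $n(\xi)=\int\chi(\xi,\sigma)\,dF_\xi(\sigma)$. Put $Y:=k\cdot z-Kn$ and $Y^\delta:=k\cdot z-K_\delta n$. The function $Y^\delta$ is continuous, and $\|Y-Y^\delta\|_{L^1(\mu)}\le e_\delta$. The integrals $\int K_\delta(\xi,\cdot)\,d\nu[S]$ converge uniformly in $\xi$, so \eqref{LLN} gives
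\[
\limsup_{N\to\infty}\frac1N\sum_{j=1}^N|Y_j(S)-Y^\delta(\xi_j)|\le e_\delta .
\]
By maximality and \eqref{flip}, $\sigma_j\le Y_j(S)$ for $j\in S$, and $\sigma_j\ge Y_j(S)$ for $j\notin S$. With $\psi(s):=\min\{1,s_+\}$, we obtain in the limit
\[
\int\Big(\chi\,\psi(\sigma-Y^\delta)+(1-\chi)\,\psi(Y^\delta-\sigma)\Big)\,d\Pi\le e_\delta .
\]
Letting $\delta\to0$ shows that $\chi=0$ a.e. on $\{\sigma>Y\}$ and $\chi=1$ a.e. on $\{\sigma<Y\}$. Hence $n$ solves \eqref{FP}. By Lemma~\ref{lem:unique}(i), it does not depend on the subsequence. By \eqref{conc2}, $\nu_z^N\rightharpoonup n\mu$. This holds for every $z$, and so Theorem~\ref{thm1} applies.

(ii) Fix $j$. By \eqref{pot}, the second limit in \eqref{LLN} tends to zero with $\delta$. Combined with \eqref{conc2}, this gives $Y_j(S)\to Y_z(\xi_j)$, uniformly over the sets $S$ which are heavy at $z$. Suppose that $Y_z(\xi_j)>\sigma_j$. By \eqref{flip}, there is $c>0$ such that $w_{Nz}(S)\le e^{-cN}w_{Nz}(S\cup\{j\})$ for large $N$ and all heavy $S\not\ni j$. Summing over $S$, we get
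\[
1-\pi_j(Nz)\le e^{-cN}+2^{-N}.
\]
If $Y_z(\xi_j)<\sigma_j$, the same argument with heavy sets $S\ni j$ bounds $\pi_j(Nz)$.

Finally, take a monotone family on the axis with the stated limits, and let $F_\xi$ be given by Lemma~\ref{lem:unique}. By \eqref{FP},
\[
\int F_\xi(-\infty)\,d\mu\le\int n_{(x,0,0)}\,d\mu\le\int F_\xi(+\infty)\,d\mu\quad\text{for all }x.
\]
Hence $F_\xi$ is a probability distribution function for a.e. $\xi$. On the axis, the limit of the corresponding random gas solves the same relation \eqref{FP} as the given family, so the two agree there. The extension is unique by Lemma~\ref{lem:unique}.
\end{proof}

\begin{remark}
The proof of (i) and (ii) is unchanged if $(\xi_1,\sigma_1)$ is a deterministic trial soliton with $p_1\ne q_1$ which satisfies \eqref{pot} and, for KP-II, interlaces no point of $\operatorname{supp}\mu$. This shows that KP-II solitons must in general be counted with a sign.

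Indeed, let $\mu$ be the uniform measure on $\{(\eta,-\eta):1\le\eta\le2\}$, and let $n_{(x,0,0)}=\min\{1,x_+/L\}$. This family is monotone on the axis when $L$ is large. For a trial soliton with $0<q_1<p_1<1$, we compute on the segment $0<x<L$ of the axis that
\[
\partial_xY(\xi_1)=\int_{q_1}^{p_1}\Big(1-\frac1L\log\frac{4-\kappa^2}{1-\kappa^2}\Big)\,d\kappa .
\]
This is negative when $q_1$ is close to $1$, while $\partial_xY(\xi_1)=p_1-q_1>0$ outside the segment. For suitable $\sigma_1$ the trial soliton thus meets the axis three times, and the limit of $\pi_1$ drops from $1$ to $0$ at the middle crossing. Such a reversal cannot occur for KdV, where $\partial_x\pi_j=\phi_j^2$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AN} A. Aggarwal and M. Nicoletti, \emph{Hydrodynamic limit of the Toda lattice}, arXiv:2611.23805 (2026).

\bibitem{BBDER} G. Biondini, T. Bonnemain, B. Doyon, G. El and G. Roberti, \emph{Kinetic equations for a two-dimensional soliton gas}, arXiv:2606.30582 (2026).

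\bibitem{BDS} C. Boldrighini, R. L. Dobrushin and Yu. M. Sukhov, \emph{One-dimensional hard rod caricature of hydrodynamics}, J. Stat. Phys. \textbf{31} (1983), 577--616.

\bibitem{BBDRE} T. Bonnemain, G. Biondini, B. Doyon, G. Roberti and G. A. El, \emph{Two-dimensional stationary soliton gas}, Phys. Rev. Research \textbf{7} (2025), 013143.

\bibitem{CS} D. A. Croydon and M. Sasada, \emph{Generalized hydrodynamic limit for the box--ball system}, Commun. Math. Phys. \textbf{383} (2021), 427--463.

\bibitem{D} B. Doyon, \emph{Where solitons are in a KdV soliton gas}, arXiv:2605.18093 (2026).

\bibitem{DSY} B. Doyon, H. Spohn and T. Yoshimura, \emph{A geometric viewpoint on generalized hydrodynamics}, Nuclear Phys. B \textbf{926} (2018), 570--583.

\bibitem{El} G. A. El, \emph{The thermodynamic limit of the Whitham equations}, Phys. Lett. A \textbf{311} (2003), 374--383.

\bibitem{EK} G. A. El and A. M. Kamchatnov, \emph{Kinetic equation for a dense soliton gas}, Phys. Rev. Lett. \textbf{95} (2005), 204101.

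\bibitem{GGJM} M. Girotti, T. Grava, R. Jenkins and K. McLaughlin, \emph{Rigorous asymptotics of a KdV soliton gas}, Commun. Math. Phys. \textbf{384} (2021), 733--784.

\bibitem{GGJMM} M. Girotti, T. Grava, R. Jenkins, K. McLaughlin and A. Minakov, \emph{Soliton versus the gas: Fredholm determinants, analysis, and the rapid oscillations behind the kinetic equation}, Comm. Pure Appl. Math. \textbf{76} (2023), 3233--3299.

\bibitem{GLW} Y. Guo, Y. Luo and J. Wei, \emph{Complete classification and nondegeneracy of $N$-component cubic nonlinear Schr\"odinger system in $\R$}, arXiv:2606.16544 (2026).

\bibitem{H} W. Hoeffding, \emph{The strong law of large numbers for $U$-statistics}, Institute of Statistics Mimeo Series 302, University of North Carolina, 1961.

\bibitem{HD} F. H\"ubner and B. Doyon, \emph{Existence and uniqueness of solutions to the generalized hydrodynamics equation}, arXiv:2411.04922 (2024).

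\bibitem{KM} I. Kay and H. E. Moses, \emph{Reflectionless transmission through dielectrics and scattering potentials}, J. Appl. Phys. \textbf{27} (1956), 1503--1508.

\bibitem{KW} Y. Kodama and L. Williams, \emph{KP solitons and total positivity for the Grassmannian}, Invent. Math. \textbf{198} (2014), 637--699.

\bibitem{KT} A. Kuijlaars and A. Tovbis, \emph{On minimal energy solutions to certain classes of integral equations related to soliton gases for integrable systems}, Nonlinearity \textbf{34} (2021), 7227--7254.

\bibitem{L} N. S. Landkof, \emph{Foundations of Modern Potential Theory}, Springer, Berlin, 1972.

\bibitem{LL} P. D. Lax and C. D. Levermore, \emph{The small dispersion limit of the Korteweg--de Vries equation. I}, Comm. Pure Appl. Math. \textbf{36} (1983), 253--290.

\bibitem{S} J. Satsuma, \emph{$N$-soliton solution of the two-dimensional Korteweg--de Vries equation}, J. Phys. Soc. Japan \textbf{40} (1976), 286--290.

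\bibitem{Sh} S. Sheffield, \emph{Random surfaces}, Ast\'erisque \textbf{304} (2005).

\bibitem{Z} V. E. Zakharov, \emph{Kinetic equation for solitons}, Sov. Phys. JETP \textbf{33} (1971), 538--541.
\end{thebibliography}
\end{document}
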